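\documentclass[letterpaper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Route}{\textsc{Route}}
\newcommand{\Probe}{\textsc{Probe}}
\newcommand{\Respond}{\textsc{Respond}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dem}{dem}
\DeclareMathOperator{\imb}{imb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sign}{sign}

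\title{Graph and Hypergraph Partitioning with Momentum:\\
$O(\sqrt{\log n})$-Approximations from Few Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chen, Orecchia and Tani gave two algorithms for minimum ratio-cut on hypergraphs with polymatroidal cut functions. One achieves ratio $O(\sqrt{\log n})$ by semidefinite programming. The other achieves ratio $O(\log n)$ with polylogarithmically many submodular minimizations. Having the better ratio at the lower cost has been open even for undirected graphs, where Sherman's algorithm needs $n^{\Omega(1)}$ maximum flows to reach $O(\sqrt{\log n})$.

We give an $O(\sqrt{\log n})$-approximation for ratio-cut on weighted undirected graphs that runs in nearly-linear time. We obtain the same ratio with polylogarithmically many submodular minimizations for symmetric polymatroidal cut functions of bounded rank, and for the cut functions $\min\{|S|,|h\setminus S|\}^a$ of any rank. With $n^{o(1)}$ minimizations we obtain it for symmetric cut functions of rank $n^{o(1)}$, and more generally whenever an optimal cut has imbalance $n^{o(1)}$. For arbitrary polymatroidal cut functions we obtain ratio $O(\sqrt{\log n/\epsilon})$ with $\tO(n^\epsilon)$ minimizations.

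The main tool is a random walk that carries a vector of signs and follows the corresponding signed sum of a few precomputed flows. It takes the place of the chaining argument of Arora, Rao and Vazirani.
\end{abstract}

\section{Introduction}

Algorithms for sparsest cut have long faced a choice between accuracy and speed. The best known ratio is the $O(\sqrt{\log n})$ of Arora, Rao and Vazirani~\cite{ARV}. The fastest algorithms solve only polylogarithmically many single-commodity flow problems, and their ratios are close to $\log n$. Chen, Orecchia and Tani~\cite{COT} carried both kinds of algorithm to a broad class of hypergraph objectives, and the same gap appears there. This paper closes the gap for undirected graphs and for a large part of that class.

We begin with the problem. A weighted hypergraph $G=(V,E,w,\mu)$ has hyperedges $h\subseteq V$ with positive integer weights $w_h$, and non-negative integer vertex weights $\mu$. We write $n=|V|$ and $p=n+\sum_{h\in E}|h|$. The \emph{rank} of $G$ is $\max_h|h|$.

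\begin{definition}[Polymatroidal Ratio-Cut~\cite{COT}]
Each hyperedge $h$ comes with non-decreasing submodular functions $F_h^-,F_h^+:2^h\to\R$ that vanish on $\varnothing$. Its \emph{cut function} is
\[
\delta_h(S)=\min\{F_h^-(h\cap S),\,F_h^+(h\setminus S)\},
\]
and it is \emph{symmetric} if $F_h^-=F_h^+$. Let $\delta_G=\sum_h w_h\delta_h$. For a set $S$ with $\mu(S),\mu(\bar S)>0$, let
\[
\Psi_G(S)=\frac{\delta_G(S)}{\min\{\mu(S),\mu(\bar S)\}}.
\]
The \emph{minimum ratio-cut problem} asks for a set that attains $\Psi_G^*=\min_S\Psi_G(S)$.
\end{definition}

\noindent
The \emph{standard} cut function has $F_h^\pm(T)=\min\{1,|T|\}$, and on hyperedges of size two it gives undirected graphs. The \emph{directed} cut function counts only tail vertices in $F_h^-$ and only head vertices in $F_h^+$, and on hyperedges of size two it gives directed graphs. Taking $\mu=\ones$ gives expansion, and taking $\mu$ to be the weighted degree gives conductance.

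\paragraph{Previous Work on Polylogarithmically Many Flows}
Khandekar, Rao and Vazirani~\cite{KRV} introduced the cut-matching game and obtained ratio $O(\log^2n)$ on graphs. Arora and Kale~\cite{AK} and Orecchia et al.~\cite{OSVV} improved this to $O(\log n)$. Recently Spalding-Jamieson~\cite{SJ} gave a cut player that achieves $O(\log n/\log\log n)$. This matches Sherman's lower bound~\cite{She09} for cut-matching games that do not re-route flow. For polymatroidal cut functions, \cite{COT} achieves $O(\log n)$ with polylogarithmically many decomposable submodular minimizations.

\paragraph{Previous Work on the Ratio $O(\sqrt{\log n})$}
Arora, Hazan and Kale~\cite{AHK} reached this ratio on graphs in time $\tO(n^2)$. Sherman~\cite{She09} obtained ratio $O(\sqrt{\log n/\epsilon})$ with $\tO(n^\epsilon)$ maximum flows. Kolmogorov~\cite{Kol} simplified and parallelized that algorithm, and Lau, Tung and Wang~\cite{LTW} extended it to directed graphs and to standard and directed hypergraphs. See also~\cite{KSJ} for balanced separators. In Sherman's trade-off, a ratio of $O(\sqrt{\log n})$ forces $\epsilon$ to be a constant, so the running time exceeds linear by a polynomial factor. For general polymatroidal cut functions, \cite{COT} reaches the ratio by solving a semidefinite program. A recent preprint~\cite{OAI} gives an integrality gap of $\Omega(\sqrt{\log n}/(\log\log n)^3)$ for the relaxation of~\cite{ARV}, which leaves little room to improve the ratio through that relaxation.

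\paragraph{Our Contributions}
\begin{itemize}
\item We give an $O(\sqrt{\log n})$-approximation for undirected graphs in nearly-linear time. To our knowledge, this ratio was not previously known even in time $m^{1+o(1)}$, where $m$ is the number of edges.
\item For polymatroidal cut functions, we improve the ratio of the fast algorithm of~\cite{COT} from $O(\log n)$ to $O(\sqrt{\log n})$ when an optimal cut has small \emph{imbalance}, and when the cut functions are powers of the cardinality. With no hypothesis on the cut functions, we prove Sherman's trade-off.
\item We construct a multi-commodity flow with the guarantee of~\cite{ARV} by an explicit random walk, whose analysis takes about a page.
\end{itemize}

\paragraph{Related Techniques}
Our outer loop is the matrix multiplicative weights method of~\cite{AK,OSVV}, with the balanced and unbalanced cases of~\cite{ARV,AK}. The model and the view of hypergraph flows as flows in the factor graph come from~\cite{COT}. Routing a demand in both directions to handle directed cuts follows~\cite{Lou,LTW}. Adding a momentum variable to a Markov chain is the idea of lifted chains~\cite{CLP,DHN}, and our sign flips resemble those of the zig-zag process~\cite{BFR}. Using the noise operator to control low-degree projections is familiar from Pisier's work on $K$-convexity~\cite{Pis}. Hitting long paths with random nodes goes back to Ullman and Yannakakis~\cite{UY}.

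\paragraph{Paper Organization}
Section~\ref{sec.results} states the results and outlines the proof. Section~\ref{sec.prelim} lists the tools we cite. Section~\ref{sec.flows} relates hypergraph flows to cuts. Section~\ref{sec.walk} analyzes the random walk, and Section~\ref{sec.family} builds the flows that it follows. Section~\ref{sec.respond} samples the walk efficiently. Section~\ref{sec.final} completes the proofs. Two calculations are deferred to Appendix~\ref{sec.omitted}.

\section{Our Results}\label{sec.results}

Throughout, $\tO(\cdot)$ hides factors polylogarithmic in $p$, and arithmetic operations take unit time. As in~\cite{COT}, the input is polynomially bounded: the weights are at most $p^{O(1)}$, and all non-zero values of $\Psi_G$ lie in $[p^{-C_0},p^{C_0}]$ for a constant $C_0$. We fix $d=\lceil C_1\ln n\rceil$, where $C_1\ge4$ is the constant of Fact~\ref{fact.tools}(4). We have not tried to optimize any constants.

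\subsection{Undirected Graphs}

\begin{theorem}\label{thm.graph}
There is a randomized algorithm that, given an undirected graph with $n$ vertices, $m$ edges, and edge and vertex weights, runs in time $\tO(n+m)$ and with high probability returns a cut of ratio $O(\sqrt{\log n})\cdot\Psi_G^*$.
\end{theorem}

\subsection{Polymatroidal Cut Functions}

We measure cost by the number of calls to the following primitive. The \emph{base polytope} $\cB(\delta_h)$ consists of the $y\in\R^h$ with $y(h)=0$ and $y(T)\le\delta_h(T)$ for all $T\subseteq h$. A \emph{hypergraph flow} is a collection $y=(y_h)_{h\in E}$ with $y_h\in w_h\cB(\delta_h)$. Its \emph{demand} is $\dem(y)=\sum_hy_h\in\R^V$.

\begin{definition}[Flow Oracle]
The \emph{flow oracle} takes $\alpha>0$ and $b\in\R^V$ with $b(V)=0$ and $|b|\le\mu$. It returns either a set $S$ with $\delta_G(S)<2\alpha\,b(S)$, or a hypergraph flow with demand $\alpha b$. Different calls use independent randomness.
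\end{definition}

\noindent
Since $b(S)\le\min\{\mu(S),\mu(\bar S)\}$, a returned set has $\Psi_G(S)<2\alpha$. One call amounts to finding primal and dual solutions of the decomposable submodular minimization problem $\min_S\delta_G(S)-\alpha b(S)$. This is the subroutine used for general cut functions in~\cite[Appendix C]{COT}. For standard and directed cut functions it is one maximum flow problem on a network of size $O(p)$, and takes time $p^{1+o(1)}$ by~\cite{CKL}. All our calls use rational inputs with polynomially bounded numerators and denominators.

\paragraph{Imbalance}
Fix a set $S$. The \emph{paying side} $T_h$ of a hyperedge $h$ is whichever of $h\cap S$ and $h\setminus S$ attains the minimum in $\delta_h(S)$. If both do, we take one of smaller size. For $i\in h$, let $u_h(i)=\max\{\delta_h(\{i\}),\delta_h(h\setminus\{i\})\}$.

\begin{definition}[Imbalance]
If $\delta_G(S)>0$, the \emph{imbalance} of $S$ is
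\[
\imb(S)=\frac1{\delta_G(S)}\sum_{h\in E}w_h\sum_{i\in T_h}u_h(i).
\]
If $\delta_G(S)=0$, we set $\imb(S)=1$.
\end{definition}

\noindent
Imbalance compares the true cost of a cut with its cost if each vertex of a paying side were charged separately. The next lemma is proved in Appendix~\ref{sec.omitted}.

\begin{lemma}\label{lem.examples}
Let $\delta_G(S)>0$.
\begin{enumerate}
\item In an undirected graph, $\imb(S)=1$.
\item For symmetric cut functions of rank $r$, $\imb(S)\le r$.
\item In a directed graph, $\imb(S)=1+\delta_G(\bar S)/\delta_G(S)$.
\item For the conductance of a directed graph or a standard hypergraph, $\imb(S)\le1/\Psi_G(S)$.
\end{enumerate}
\end{lemma}

\begin{theorem}[Main Theorem]\label{thm.main}
Let $\beta\ge1$, let $1\le k\le d$ be an integer, and put $N=\beta\sum_{j\le k}\binom dj$. There is a randomized algorithm for polymatroidal cut functions that makes $\tO(N)$ oracle calls and uses $\tO(pN^{3/2})$ additional time. With high probability it returns a cut of ratio at most
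\[
O\left(\sqrt{\log n\cdot\max\Big\{1,\frac{\log_2\beta}{k}\Big\}}\right)\cdot\min\{\Psi_G(S):\imb(S)\le\beta\}.
\]
\end{theorem}

\begin{corollary}\label{cor.main}
Suppose that some optimal cut has imbalance at most a given $\beta$.
\begin{enumerate}
\item If $\beta=O(1)$, there is an $O(\sqrt{\log n})$-approximation with $\tO(1)$ oracle calls and $\tO(p)$ additional time.
\item If $\beta=n^{o(1)}$, there is an $O(\sqrt{\log n})$-approximation with $\tO(n^{o(1)})$ oracle calls and $p^{1+o(1)}$ additional time.
\item For every $\beta\ge2$, there is an $O(\sqrt{\log n\log\beta})$-approximation with $\tO(\beta)$ oracle calls.
\end{enumerate}
\end{corollary}

\noindent
By Lemma~\ref{lem.examples}, item 2 gives an $O(\sqrt{\log n})$-approximation in total time $p^{1+o(1)}$ for standard hypergraphs of rank $n^{o(1)}$. It does the same for the conductance of directed graphs and of standard hypergraphs of any rank, whenever $\Psi_G^*\ge n^{-o(1)}$.

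The next two results need no bound on the imbalance. The first concerns a family of cut functions singled out in~\cite{COT}.

\begin{theorem}\label{thm.power}
Fix $a\in(0,1]$ and suppose that $F_h^\pm(T)=|T|^a$ for every hyperedge. There is a randomized $O(\sqrt{\log n})$-approximation that makes $\tO(1)$ oracle calls and uses $\tO(p)$ additional time. The hidden constants and exponents depend on $a$ but not on the rank.
\end{theorem}

\begin{theorem}\label{thm.general}
For arbitrary polymatroidal cut functions and any $\epsilon\in[1/\ln n,1]$, there is a randomized $O(\sqrt{\log n/\epsilon})$-approximation that makes $\tO(n^\epsilon)$ oracle calls and uses $\tO(pn^{3\epsilon/2})$ additional time.
\end{theorem}

\paragraph{What Is Not Proved}
The ideal statement would be ratio $O(\sqrt{\log n})$ with $\tO(1)$ oracle calls and $\tO(p)$ additional time for \emph{all} polymatroidal cut functions. We do not prove it. For directed graphs and standard hypergraphs whose optimal cuts have imbalance $n^{\Omega(1)}$, our bounds do not improve on the trade-off of~\cite{LTW}. Also, our algorithms return a cut but no explicit certificate of expansion.

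\subsection{The Momentum Walk}

The multiplicative weights method reduces the problem to one task. We are given a well-spread embedding $f$ of the vertices in $\R^d$. We must find either a sparse cut, or a multi-commodity flow of congestion $O(\sqrt d)$ between vertices at constant distance under $f$.

Consider an undirected graph, and route one flow $J^{(i)}$ across each coordinate of $f$. For a sign vector $g\in\{\pm1\}^d$, the flow $J_g=d^{-1/2}\sum_ig_iJ^{(i)}$ moves mass along the direction $g$. Random signs cancel, so $\E_g|J_g(e)|\le\max_i|J^{(i)}(e)|$ on every edge $e$. Thus $d$ flow computations describe $2^d$ flows, which on average cost no more than one.

Now let a particle carry a \emph{momentum} $g$ and follow $J_g$. The flow $J_g$ has sources and sinks, and we restore conservation by letting the particle flip coordinates of $g$. At a vertex $x$, these flips make $g$ drift in a direction correlated with $f(x)$, at constant speed. But $g$ is confined to a cube of diameter $2\sqrt d$. So the particle cannot stay near its starting point for more than $O(\sqrt d)$ units of time. Its trajectories form the required multi-commodity flow. The cancellation re-routes flow, so the lower bound for cut-matching games does not apply.

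Two difficulties remain. In a hypergraph or a directed graph, different flows may cross a cut in different places, and then they do not cancel. We respond by making $J_g$ a polynomial of degree $k$ in $g$. Also, trajectories may be too long to simulate. We show that when flow paths are long, the vertices can be gathered at a few hubs, so that proportionally fewer trajectories are needed.

\section{Preliminaries}\label{sec.prelim}

\paragraph{Terminals}
The \emph{terminals} are $X=\{x\in V:\mu_x>0\}$, and $\pi=\mu/\mu(V)$ is a probability measure on $X$. We assume $|X|\ge2$. For a non-negative matrix $D\in\R^{X\times X}$ and a map $z$ from $X$ to a Euclidean space, let
\[
\cE_D(z)=\sum_{x,x'}D(x,x')\,\|z(x)-z(x')\|^2.
\]

\paragraph{Network Flows}
A \emph{flow} $J$ on an undirected network assigns to each edge $uu'$ a value $J(u,u')=-J(u',u)$. Its \emph{divergence} $\dv J(u)$ is the net flow out of $u$, and $\|J\|_1=\sum_e|J(e)|$. On a network of size $M$, dynamic trees~\cite{ST} perform the following in time $O(M\log M)$. They cancel all cycles of $J$ without increasing any $|J(e)|$. They then list the endpoints and masses of the $O(M)$ paths in a decomposition of the remaining flow.

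\paragraph{Functions on the Cube}
The letter $g$ denotes a uniform element of $\{\pm1\}^d$, and $g^{\oplus i}$ is $g$ with coordinate $i$ flipped. A function on the cube has an expansion $\varphi=\sum_{I\subseteq[d]}\hat\varphi(I)\chi_I$, where $\chi_I(g)=\prod_{i\in I}g_i$. Let $\partial_i\varphi=\sum_{I\ni i}\hat\varphi(I)\chi_{I\setminus\{i\}}$ and $\mathrm T_\theta\varphi=\sum_I\theta^{|I|}\hat\varphi(I)\chi_I$. For a random variable $Y$, we write $\|Y\|_q=(\E|Y|^q)^{1/q}$.

\begin{fact}\label{fact.tools}
We use the following standard results.
\begin{enumerate}
\item (Khintchine's inequality.) $\E_g|\ip gz|\ge\|z\|/2$ for every $z\in\R^d$.
\item (Hypercontractivity~\cite{OD}.) For $0\le\theta\le1$, we have $\|\mathrm T_\theta\varphi\|_1\le\|\varphi\|_1$ and $\|\mathrm T_\theta\varphi\|_2\le\|\varphi\|_{1+\theta^2}$.
\item (von Bahr--Esseen~\cite{vBE}.) For independent centered $Y_j$ and $1\le q\le2$, we have $\E|\sum_jY_j|^q\le2\sum_j\E|Y_j|^q$. Hence, for $N$ independent copies of any $Y$,
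\[
\Big\|\tfrac1N\textstyle\sum_jY_j-\E Y\Big\|_q\le4N^{1/q-1}\|Y\|_q.
\]
\item (Johnson--Lindenstrauss~\cite{JL}.) There is a constant $C_1\ge4$ such that, with probability at least $0.9$, a suitably scaled Gaussian map to $\R^d$ preserves all squared distances among $n$ given points up to a factor $1\pm\frac12$.
\item (Golden--Thompson.) $\tr e^{A+B}\le\tr(e^Ae^B)$ for symmetric matrices $A$ and $B$.
\end{enumerate}
\end{fact}

\section{Hypergraph Flows and the Cuts They Cross}\label{sec.flows}

From here until Section~\ref{sec.final} we fix a threshold $\alpha>0$. A \emph{sparse cut} is a set with $\Psi_G(S)<2\alpha$. For $S\subseteq V$, define
\[
\Delta(S)=\frac{\delta_G(S)}{\alpha\,\mu(V)}.
\]

\paragraph{The Network}
The factor graph of $G$ has a node for each vertex and each hyperedge, and an \emph{incidence edge} $\{i,h\}$ whenever $i\in h$. Replace each node by a path, attaching each of its incidence edges to a different node of that path. Identify each vertex of $G$ with the first node of its path. The result is a network $\cN$ with node set $U$, maximum degree three, and size $O(p)$.

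A hypergraph flow $y$ sends $y_h(i)$ from $i$ to $h$ along each incidence edge. Taking prefix sums along the paths extends it to a flow on $\cN$ with divergence $\dem(y)$.

Given $S\subseteq V$, let $\hat S\subseteq U$ consist of the paths of the vertices in $S$ and of the hyperedges with $T_h=h\setminus S$. The edges with exactly one endpoint in $\hat S$ are the incidence edges $\{i,h\}$ with $i\in T_h$. We denote this set of edges by $\partial S$.

\begin{definition}[Admissible Flow]
A hypergraph flow $y$ is \emph{reversible} if $-\dem(y)$ is also the demand of a hypergraph flow. A flow $J$ on $\cN$ is \emph{admissible} if there is a reversible $y$ such that $|J(\{i,h\})|\le|y_h(i)|/(\alpha\mu(V))$ on every incidence edge.
\end{definition}

\paragraph{Routing a Demand}
Let $b(V)=0$ and $|b|\le\pi$. The procedure $\Route(b)$ calls the oracle on $\mu(V)b$ and on $-\mu(V)b$. If either call returns a set, then $\Route$ returns this sparse cut. Otherwise it divides the first flow by $\alpha\mu(V)$, extends it to $\cN$, and cancels cycles. The result is an acyclic admissible flow with divergence $b$.

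\begin{lemma}\label{lem.cross}
Every admissible flow $J$ and every $S\subseteq V$ satisfy $\sum_{e\in\partial S}|J(e)|\le3\Delta(S)$.
\end{lemma}
\begin{proof}
Let $y$ be a reversible flow that witnesses admissibility. For $T\subseteq h$, apply the base polytope inequality to the positive entries of $y_h$ in $T$, and to the complement in $h$ of the negative entries in $T$. By monotonicity of $F_h^\pm$,
\begin{equation}\label{eq.capacity}
\sum_{i\in T}y_h(i)_+\le w_hF_h^-(T)
\qquad\text{and}\qquad
\sum_{i\in T}y_h(i)_-\le w_hF_h^+(T).
\end{equation}
Taking $T=T_h$ shows that the total flow of $y$ leaving $\hat S$ is at most $\delta_G(S)$. The flow entering $\hat S$ equals the flow leaving it minus $\dem(y)(S)$. Reversibility gives $-\dem(y)(S)\le\delta_G(S)$, so at most $2\delta_G(S)$ enters.
\end{proof}

Imbalance enters our analysis only through the following bound on higher moments, which is proved in Appendix~\ref{sec.omitted}.

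\begin{lemma}\label{lem.moments}
Let $J$ be a random admissible flow.
\begin{enumerate}
\item If $\imb(S)\le\beta$ and $1\le q\le2$, then $\sum_{e\in\partial S}\|J(e)\|_q\le3\beta^{1-1/q}\Delta(S)$.
\item If $F_h^\pm(T)=|T|^a$ for all $h$, then $\sum_{e\in\partial S}\|J(e)\|_{1+a}\le2a^{-2}\Delta(S)$ for every $S$.
\end{enumerate}
\end{lemma}

\section{Multi-Commodity Flows via the Momentum Walk}\label{sec.walk}

Let $f:X\to\R^d$ satisfy $\E_\pi\|f\|^2\le1$. A \emph{flow family} is a collection of flows $J_g$ on $\cN$, one for each $g\in\{\pm1\}^d$, whose divergences $b_g=\dv J_g$ vanish outside $X$ and satisfy $\E_gb_g=0$. Its \emph{gain} $\Gamma$ and its \emph{size} $B\ge0$ are defined by
\[
\Gamma=\E_g\sum_{x\in X}b_g(x)\ip g{f(x)},
\qquad
B^2=\E_g\sum_{x\in X}\frac{b_g(x)^2}{\pi(x)}.
\]

\paragraph{The Walk}
For a terminal $x$, let $\hat b_x(I)$ be the Fourier coefficients of $g\mapsto b_g(x)$. Define
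\[
\psi_x=\sum_{I\ne\varnothing}\frac{\hat b_x(I)}{|I|}\,\chi_I.
\]
We build a weighted digraph on the \emph{states} $U\times\{\pm1\}^d$, with three kinds of arcs.
\begin{itemize}
\item A \emph{move} $(u,g)\to(u',g)$ has weight $J_g(u,u')_+$, for each edge $uu'$ of $\cN$.
\item A \emph{flip} $(x,g)\to(x,g^{\oplus i})$ has weight $\frac12\big(\psi_x(g^{\oplus i})-\psi_x(g)\big)_+=\big(-g_i\,\partial_i\psi_x(g)\big)_+$, for $x\in X$ and $i\in[d]$.
\item A \emph{tick} is a loop at $(x,g)$ of weight $\pi(x)$, for $x\in X$.
\end{itemize}
The walk starts at $(x_0,g_0)$, where $x_0\sim\pi$ and $g_0$ is uniform and independent of $x_0$. In each step it follows an outgoing arc chosen with probability proportional to its weight. Let $(x_t,g_t)$ be its state at the $t$-th tick. Given an integer $T\ge1$, we choose $\tau$ uniformly from $\{1,\dots,T\}$ and stop at tick $\tau$.

\begin{theorem}\label{thm.walk}
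Both $x_0$ and $x_\tau$ have law $\pi$. Moreover:
\begin{enumerate}
\item The expected number of moves across an edge $e$ is at most $T\cdot\E_g|J_g(e)|$.
\item The expected number of steps is at most $T\big(1+\E_g\|J_g\|_1+\sqrt d\,B\big)$.
\item $\sqrt2\,B\cdot\big(\E\|f(x_0)-f(x_\tau)\|^2\big)^{1/2}\ge\Gamma-2\sqrt d/T$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The weights form a circulation.} The net weight of the moves out of $(u,g)$ is $b_g(u)$, which is zero unless $u$ is a terminal. The net weight of the flips out of $(x,g)$ is
\[
\sum_i\tfrac12\big(\psi_x(g^{\oplus i})-\psi_x(g)\big)=-\sum_I|I|\,\hat\psi_x(I)\chi_I(g)=-b_g(x),
\]
where we used $\hat b_x(\varnothing)=0$. So the weight entering each state equals the weight leaving it.

\emph{The ticks are stationary.} Let $\omega(c)$ be the weight of an arc $c$ divided by $2^d$. The walk starts in each state with probability equal to the value of $\omega$ on the tick at that state. Let $m_j(c)$ be the expected number of traversals of $c$ in the first $j$ steps, counting only steps up to and including the first tick. If $c$ leaves a state $s$, then
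\[
m_{j+1}(c)=\frac{\omega(c)}{\omega(\text{arcs out of }s)}\Big(\omega(\text{tick at }s)+\sum_{\text{non-ticks }c'\text{ into }s}m_j(c')\Big),
\]
where a missing tick has weight zero. Since $\omega$ is a circulation, induction on $j$ gives $m_j(c)\le\omega(c)$. In particular, the expected number of steps until the first tick is finite. The law of that tick is dominated by the restriction of $\omega$ to the ticks. Both have total mass one, so they are equal. Hence every $(x_t,g_t)$ has the law of $(x_0,g_0)$, and each arc $c$ is traversed at most $T\omega(c)$ times in expectation up to tick $T$. This proves item 1.

By Parseval's identity,
\begin{equation}\label{eq.parseval}
\sum_i\E_g(\partial_i\psi_x)^2=\sum_{I\ne\varnothing}\frac{\hat b_x(I)^2}{|I|}\le\E_g\,b_g(x)^2.
\end{equation}
Two applications of Cauchy--Schwarz bound the total $\omega$-weight of the flips by $\sqrt d\sum_x(\E_gb_g(x)^2)^{1/2}\le\sqrt d\,B$. This proves item 2.

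\emph{The momentum drifts.} For a terminal $x$, define the \emph{drift}
\[
\xi(x,g)=\frac1{\pi(x)}\sum_i\big(-g_i\,\partial_i\psi_x(g)\big)_+\,(g^{\oplus i}-g)\in\R^d.
\]
Its $i$-th coordinate is $2\partial_i\psi_x(g)/\pi(x)$ if $g_i\,\partial_i\psi_x(g)<0$, and zero otherwise. The function $\partial_i\psi_x$ does not depend on $g_i$. Therefore
\[
\E_g\,\xi_i(x,g)=\frac{\hat b_x(\{i\})}{\pi(x)}
\qquad\text{and}\qquad
\E_g\,\xi_i(x,g)^2=\frac{2\,\E_g(\partial_i\psi_x)^2}{\pi(x)^2}.
\]
Write $\xi_t=\xi(x_t,g_t)$. Stationarity and~\eqref{eq.parseval} give
\begin{equation}\label{eq.drift}
\E\ip{f(x_t)}{\xi_t}=\Gamma
\qquad\text{and}\qquad
\E\|\xi_t\|^2\le2B^2.
\end{equation}

In one step from a state $(x,g)$ with $x\in X$, the expected change of the momentum is $\xi(x,g)$ times the probability of a tick. At all other states the momentum does not change. So the current momentum, minus the sum of the drifts at the ticks taken so far, is a martingale with bounded increments. Tick $T$ occurs after a finite expected number of steps, so optional stopping gives
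\[
\E[g_T-g_0\mid x_0]=\sum_{t=1}^T\E[\xi_t\mid x_0].
\]
Take the inner product with $f(x_0)$. Using $\|g_T-g_0\|\le2\sqrt d$, then~\eqref{eq.drift} and Cauchy--Schwarz,
\[
\frac{2\sqrt d}T\ \ge\ \E\ip{f(x_0)}{\xi_\tau}
\ =\ \Gamma-\E\ip{f(x_\tau)-f(x_0)}{\xi_\tau}
\ \ge\ \Gamma-\sqrt2\,B\,\big(\E\|f(x_0)-f(x_\tau)\|^2\big)^{1/2}.
\]
This is item 3.
\end{proof}

\section{Flow Families from Few Oracle Calls}\label{sec.family}

We now build a flow family by interpolating the flows computed for a few random directions. Fix an integer $1\le k\le d$ and a number $0<\theta\le\frac12$, and let
\[
K(g,g')=\sum_{1\le|I|\le k}\theta^{|I|}\chi_I(g)\chi_I(g'),
\qquad
\Lambda=\sum_{j=1}^k\binom dj\theta^{2j}.
\]
For every $g'$ we have $\E_gK(g,g')=0$ and $\E_gK(g,g')^2=\Lambda$. We call the parameters $(k,\theta,N)$ \emph{valid} if $N$ is an integer with $N\ge\max\{N_0,(1+\Lambda)/\theta^2\}$, where $N_0=10\cdot2^{16}$.

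A \emph{sample} consists of $N$ independent, identically distributed pairs $(g^{(j)},J^{(j)})$. In each pair, $g^{(j)}$ is uniform, and $J^{(j)}$ is an admissible flow whose divergence $b^{(j)}$ satisfies $|b^{(j)}|\le\pi$. In particular, $b^{(j)}$ vanishes outside $X$. The flow may depend on $g^{(j)}$ and on further randomness. A sample defines the flow family
\begin{equation}\label{eq.family}
J_g=\frac1N\sum_{j=1}^NK(g,g^{(j)})\,J^{(j)}.
\end{equation}
We write $\E$ for the expectation over the sample.

\subsection{Gain, Size and Evaluation}

\begin{lemma}\label{lem.family}
For valid parameters, the family~\eqref{eq.family} has the following properties.
\begin{enumerate}
\item $\Gamma=\frac\theta N\sum_j\sum_xb^{(j)}(x)\ip{g^{(j)}}{f(x)}$.
\item $\E B^2\le2\theta^2$.
\item For every outcome of the sample, $B\le\sqrt\Lambda$ and $\E_g\|J_g\|_1\le\frac{\sqrt\Lambda}N\sum_j\|J^{(j)}\|_1$.
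\item After preprocessing in time polynomial in $d$, one step of the walk takes time $O(Nd)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item 1 follows from $\E_g[K(g,g')\,g]=\theta g'$.

For item 2, fix $x$ and let $\varphi(g')=\E[b^{(1)}(x)\mid g^{(1)}=g']$, so that $|\varphi|\le\pi(x)$. The mean of $b_g(x)$ over the sample is $\sum_{1\le|I|\le k}\theta^{|I|}\hat\varphi(I)\chi_I(g)$. As a function of $g$, it has $2$-norm at most $\theta\pi(x)$. The variance of $b_g(x)$, averaged over $g$, is at most $\Lambda\pi(x)^2/N\le\theta^2\pi(x)^2$. Add the two contributions, divide by $\pi(x)$, and sum over $x$.

Item 3 follows from the triangle inequality and $\|K(\cdot,g')\|_2=\sqrt\Lambda$.

For item 4, note that $\psi_x(g)=\frac1N\sum_j\tilde K(g,g^{(j)})\,b^{(j)}(x)$, where $\tilde K$ is $K$ with the term of $I$ divided by $|I|$. If $g$ and $g'$ have Hamming distance $s$, then $\sum_{|I|=j}\chi_I(g)\chi_I(g')$ is the coefficient of $z^j$ in $(1+z)^{d-s}(1-z)^s$. So both kernels can be tabulated as functions of $s$. A state has at most three moves and $d$ flips. Once the $N$ distances from $g$ to the $g^{(j)}$ are known, each of these weights takes time $O(N)$.
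\end{proof}

\subsection{Crossing a Fixed Cut}

\begin{definition}[Controlled Cut]
Let $\kappa\ge1$. A set $S$ is \emph{$\kappa$-controlled} by the parameters $(k,\theta,N)$ if every sample satisfies
\[
\E\,\E_g\sum_{e\in\partial S}|J_g(e)|\le\kappa\,\Delta(S).
\]
\end{definition}

\begin{lemma}\label{lem.edge}
For every edge $e$ and every $q\in[1,2]$,
\[
\E\,\E_g|J_g(e)|\le2\|J^{(1)}(e)\|_1+2^{-k}\|J^{(1)}(e)\|_{1+4\theta^2}+4\sqrt\Lambda\,N^{1/q-1}\|J^{(1)}(e)\|_q.
\]
\end{lemma}
\begin{proof}
Let $\varphi(g')=\E[J^{(1)}(e)\mid g^{(1)}=g']$. By Jensen's inequality, each norm of $\varphi$ is at most the corresponding norm of $J^{(1)}(e)$. As a function of $g$, the mean of $J_g(e)$ over the sample is
\[
\mathrm T_\theta\varphi-\hat\varphi(\varnothing)-\sum_{|I|>k}\theta^{|I|}\hat\varphi(I)\chi_I.
\]
The first two terms each have $1$-norm at most $\|\varphi\|_1$. The last term has $2$-norm at most $2^{-k}\|\mathrm T_{2\theta}\varphi\|_2\le2^{-k}\|\varphi\|_{1+4\theta^2}$, by Fact~\ref{fact.tools}(2).

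It remains to bound the deviation from the mean. For fixed $g$, apply Fact~\ref{fact.tools}(3) to $Y=K(g,g^{(1)})J^{(1)}(e)$. Then average the $q$-th powers over $g$, using $\E_g|K(g,g')|^q\le\Lambda^{q/2}$ for every $g'$. This gives the last term of the lemma.
\end{proof}

\begin{lemma}\label{lem.params}
Each of the following choices is valid and has the stated property.
\begin{enumerate}
\item Given $\beta$ and $k$, let $\theta=\frac12\max\{1,\frac1k\log_2\beta\}^{-1/2}$ and $N=N_0+\big\lceil5\beta\sum_{j\le k}\binom dj\big\rceil$. Every $S$ with $\imb(S)\le\beta$ is $21$-controlled.
\item Suppose $F_h^\pm(T)=|T|^a$ for all $h$. Let $k=1$, $\theta=\sqrt a/2$ and $N=N_0+\lceil4/a+d^{1/a}\rceil$. Every $S$ is $15a^{-2}$-controlled.
\item Given $\epsilon\in(0,1]$, let $k=d$, $\theta=\sqrt{\epsilon\ln n/d}$ and $N=N_0+\lceil n^\epsilon/\theta^2\rceil$. Every $S$ is $6$-controlled.
\end{enumerate}
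\end{lemma}
\begin{proof}
In items 1 and 2 we sum Lemma~\ref{lem.edge} over $e\in\partial S$. By Lemma~\ref{lem.cross}, its first term contributes at most $6\Delta(S)$.

For item 1, validity follows from $\theta^{-2}\le4\beta$ and $\Lambda/\theta^2\le\sum_{j\le k}\binom dj$. Take $q=2$ and use Lemma~\ref{lem.moments}(1). The second term contributes at most $3\cdot2^{-k}\beta^{4\theta^2}\Delta(S)\le3\Delta(S)$. The third contributes at most $12\sqrt{\beta\Lambda/N}\,\Delta(S)\le12\Delta(S)$.

For item 2, we have $(1+\Lambda)/\theta^2=4/a+d\le N$. Take $q=1+a=1+4\theta^2$ and use Lemma~\ref{lem.moments}(2). Since $\sqrt\Lambda\le\sqrt d\le N^{1-1/q}$, the second and third terms contribute at most $(1+8)a^{-2}\Delta(S)$.

For item 3, we have $1+\Lambda=(1+\theta^2)^d\le n^\epsilon$. Here $K(g,g')=\prod_i(1+\theta g_ig_i')-1$. The product is non-negative and has mean one, so $\E_g|K(g,g')|\le2$. Now apply the triangle inequality to~\eqref{eq.family} and use Lemma~\ref{lem.cross}.
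\end{proof}

\section{Sampling the Walk in Nearly-Linear Time}\label{sec.respond}

A \emph{response} is a non-negative matrix $D\in\R^{X\times X}$ whose row and column sums at each $x$ are at most $2\pi(x)$. This section proves the following theorem.

\begin{theorem}\label{thm.respond}
Fix valid parameters $(k,\theta,N)$. There is a randomized procedure $\Respond$ that takes $v:X\to\R^d$ with $\E_\pi v=0$ and $\E_\pi\|v\|^2=1$, and returns a sparse cut or a response $D$. We set $D=0$ if it returns a cut. For an absolute constant $c_0\in(0,1)$:
\begin{enumerate}
\item With probability at least $0.6$, it returns a cut or $\cE_D(v)\ge c_0$.
\item Every $\kappa$-controlled set $S$ satisfies $\E\,\cE_D(\ones_S)\le O(\kappa\sqrt d/\theta)\cdot\Delta(S)$.
\item It makes at most $4N$ oracle calls and uses $\tO(pN^{3/2})$ additional time in expectation. The matrices $D$ and $D^\top$ can be applied to a vector in time $\tO(p)$.
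\end{enumerate}
\end{theorem}

\subsection{The Unbalanced Case}

Let $A=\{x:\|v(x)\|>4\}$ and $A'=\{x:\|v(x)\|\le2\}$. Markov's inequality gives $\pi(A)\le\frac1{16}$ and $\pi(A')\ge\frac34$.

Suppose that $\sum_{x\in A}\pi(x)\|v(x)\|^2\ge\frac14$. We call $\Route$ on the demand $\pi\ones_A-\frac{\pi(A)}{\pi(A')}\pi\ones_{A'}$. If it returns a flow, we let $D$ record the endpoints and masses of a path decomposition. Each pair $(x,x')\in A\times A'$ has $\|v(x)-v(x')\|\ge\|v(x)\|/2$, so $\cE_D(v)\ge\frac1{16}$. Lemma~\ref{lem.cross} gives $\cE_D(\ones_S)\le3\Delta(S)$. This proves Theorem~\ref{thm.respond} in this case.

Otherwise, let $f(x)$ be the projection of $v(x)$ onto the ball of radius $4$ about the origin. Then $\E_\pi\|f\|^2\le1$ and $\E_\pi\|v-f\|^2<\frac14$, so $f$ has standard deviation at least $\frac12$. For independent $x,x'\sim\pi$, this gives $\E\|f(x)-f(x')\|^2\ge\frac12$. All distances under $f$ are at most $8$, and hence
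\begin{equation}\label{eq.spread}
\E\|f(x)-f(x')\|\ge\tfrac1{16}.
\end{equation}
Projection onto a ball does not increase distances, so $\cE_D(v)\ge\cE_D(f)$ for every response. We work with $f$ for the rest of the section.

\subsection{Short Paths or Few Hubs}

The procedure $\Probe$ computes one pair of the sample. It discards a small mass of flow paths, namely those that meet a random set of nodes. It then uses paths through a slightly larger random set to gather all terminals at \emph{hubs}.

We use the \emph{proportional decomposition} of an acyclic flow with divergence $b$. A mass $b(x)_+$ starts at each node $x$. At a node $u$, it stops or follows an outgoing edge, with probabilities proportional to $b(u)_-$ and to the outgoing flows. This defines a measure on simple paths whose edge loads equal the flow. We never list these paths. Let $\epsilon_0=2^{-15}$.

\begin{center}
\fbox{\parbox{0.94\textwidth}{
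\textbf{Algorithm 1:} $\Probe(g)$. If a call to $\Route$ returns a sparse cut, return that cut.
\begin{enumerate}
\item Let $z(x)=\ip g{f(x)}$, and let $t$ be a $\pi$-median of $z$. Set $b(x)=\pi(x)\sign(z(x)-t)$ where $z(x)\ne t$. Set the remaining entries so that $|b|\le\pi$, $b(V)=0$, and $\mu(V)b$ is integral. Let $\cP$ be the proportional decomposition of $H_0=\Route(b)$.
\item If $\cP$ has mass at most $\epsilon_0$, return $J=0$, $Q=X$ and $C=\diag(\pi)$.
\item Order $U$ uniformly at random. Let $Q_0=\varnothing$, and for $i\ge1$ let $Q_i$ consist of the first $\min\{2^{i-1},|U|\}$ nodes. Take the least $i\ge0$ such that the paths meeting $Q_{i+1}$ have mass more than $\epsilon_0$. Let $J$ be the flow formed by the paths that avoid $Q_i$, and let $Q=Q_{i+1}$.
\item Let $r(x)$ be the mass of the paths that start at $x$ and meet $Q$. Let $A_0=\{x\in X:r(x)\ge\epsilon_0\pi(x)/2\}$. For each $x\in A_0$, stop these paths at their first node in $Q$ and scale them by $\pi(x)/r(x)$. Call the resulting flow $H_1$.
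\item Let $H_2=\Route\big(\pi(A_0)\pi-\pi\ones_{A_0}\big)$ and $H=(H_1+H_2)/\pi(A_0)$. Then $\dv H=\pi-\lambda$ for a probability measure $\lambda$ on $Q$. Decompose $H$ into paths, and add paths of length zero of mass $\min\{\pi(u),\lambda(u)\}$ at each node $u$. Their endpoints form a coupling $C$ of $\pi$ and $\lambda$. Return $(J,Q,C)$.
\end{enumerate}}}
\end{center}

\noindent
In the analysis we set $J=0$ when $\Probe$ returns a cut. Define
\[
s(g)=\big(\E_\pi z^2\big)^{1/2}
\qquad\text{and}\qquad
\gamma(g)=\E_\pi|z-t|-\frac{s(g)}{128}.
\]

\begin{lemma}\label{lem.probe}
$\Probe(g)$ makes at most four oracle calls and uses $\tO(p)$ additional time. The flow $J$ is admissible, $|\dv J|\le\pi$, and $\E\big[|Q|\cdot\|J\|_1\big]=O(p\log p)$. If no cut is returned, then:
\begin{enumerate}
\item $\sum_x\dv J(x)\ip g{f(x)}\ge\gamma(g)$.
\item $C$ has $O(p)$ non-zero entries. For every $S$, the pairs separated by $\hat S$ have mass $O(\Delta(S))$ under $C$.
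\end{enumerate}
Finally, $\E_g\gamma(g)\ge\frac1{128}$ and $\E_g\gamma(g)^2\le1$.
\end{lemma}

\begin{proof}
\emph{Running time.} Fix a set of nodes. One pass in reverse topological order computes, for each node $u$, the probability that a path at $u$ avoids the set from there on. One forward pass computes the mass that reaches $u$ without having met the set, for any given starting masses. Products of these quantities give the masses and edge loads in steps 3 and 4. There are $O(\log p)$ sets $Q_i$ to examine.

\emph{The flow $J$.} It consists of some of the paths of $H_0$, so it is admissible and $|\dv J|\le\pi$. The discarded paths have mass at most $\epsilon_0$. Their divergence $b'$ therefore satisfies $|b'|\le\pi$ and $\sum_x|b'(x)|\le2\epsilon_0$. By Cauchy--Schwarz,
\[
\Big|\sum_xb'(x)z(x)\Big|\le\sqrt{2\epsilon_0}\,s(g)=\frac{s(g)}{128}.
\]
Since $\sum_xb(x)z(x)=\E_\pi|z-t|$, item 1 follows.

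For a fixed $i$, a path with $\ell$ nodes avoids $Q_i$ with probability at most $e^{-\ell|Q_i|/|U|}$. Its expected contribution to the total length of the avoiding paths is thus at most $|U|/\max\{1,|Q_i|\}$ times its mass. The total mass of $\cP$ is at most one, and $|Q_{i+1}|\le2\max\{1,|Q_i|\}$. Summing over the $O(\log p)$ possible values of $i$ gives $\E[|Q|\cdot\|J\|_1]=O(p\log p)$.

\emph{The coupling $C$.} Item 2 is immediate if the procedure stops in step 2. Otherwise $\epsilon_0<\sum_xr(x)\le\pi(A_0)+\epsilon_0/2$, so $\pi(A_0)\ge\epsilon_0/2$. On every edge, $|H_1|\le(2/\epsilon_0)|H_0|$. Lemma~\ref{lem.cross}, applied to $H_0$ and $H_2$, now gives $\sum_{e\in\partial S}|H(e)|=O(\Delta(S))$. Every path whose endpoints are separated by $\hat S$ uses an edge of $\partial S$. This proves item 2.

\emph{The moments of $\gamma$.} For independent $x,x'\sim\pi$, we have $\E_\pi|z-t|\ge\frac12\E|z(x)-z(x')|$. Khintchine's inequality and~\eqref{eq.spread} give $\E_g\E_\pi|z-t|\ge\frac1{64}$. Also $\E_gs(g)^2=\E_\pi\|f\|^2\le1$, so $\E_g\gamma(g)\ge\frac1{128}$. A median minimizes the mean absolute deviation, so $0\le\E_\pi|z-t|\le s(g)$. Hence $|\gamma(g)|\le s(g)$.
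\end{proof}

\subsection{Completing the Response: Proof of Theorem~\ref{thm.respond}}

Let $c_1=1/(40\cdot512^2)$. For a coupling $C$ of $\pi$ and $\lambda$, and a hub $o$ with $\lambda(o)>0$, let $\nu_o=C(\cdot,o)/\lambda(o)$. This is a probability measure on $X$, and $\sum_o\lambda(o)\nu_o=\pi$. Call $o$ \emph{light} if $\lambda(o)<c_1/(1000|Q|)$.

\begin{center}
\fbox{\parbox{0.94\textwidth}{
\textbf{Algorithm 2:} $\Respond$ in the balanced case.
\begin{enumerate}
\item Run $\Probe$ independently on $N$ uniform directions $g^{(j)}$. If any run returns a sparse cut, return it. Otherwise form the family~\eqref{eq.family} from the returned flows, and take $(Q,C)$ from a run with the smallest $|Q|$.
\item Let $T=\lceil1024\sqrt d/\theta\rceil$ and $Z=\lceil C_2|Q|\ln(2|Q|)\rceil$, for a large constant $C_2$. Perform $Z$ independent trials. In each trial, run the momentum walk to get $(x_0,x_\tau)$. Then draw hubs $o\sim C(x_0,\cdot)/\pi(x_0)$ and $o'\sim C(x_\tau,\cdot)/\pi(x_\tau)$ independently. Drop the trial if $o$ or $o'$ is light.
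\item If some hub $o$ occurs more than $2Z\lambda(o)$ times as the first hub of a remaining trial, or more than $2Z\lambda(o)$ times as the second, return $D=0$. Otherwise return
\[
D=\frac1Z\sum_{\text{remaining trials}}\nu_o\nu_{o'}^\top.
\]
\end{enumerate}}}
\end{center}

\noindent
The test in step 3 bounds the row and column sums by $\sum_o2\lambda(o)\nu_o=2\pi$, so $D$ is a response. By Theorem~\ref{thm.walk}, both $(x_0,o)$ and $(x_\tau,o')$ have law $C$.

\paragraph{Progress}
By Lemma~\ref{lem.probe}, Chebyshev's inequality and $N\ge N_0$, the average of the $\gamma(g^{(j)})$ is at least $\frac1{256}$ with probability at least $0.9$. By Lemma~\ref{lem.family}(2) and Markov's inequality, $B^2\le20\theta^2$ with probability at least $0.9$. Suppose that both events occur and that no cut is returned. Lemmas~\ref{lem.family}(1) and~\ref{lem.probe}(1) give $\Gamma\ge\theta/256$. Then Theorem~\ref{thm.walk}(3) gives
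\[
\E\|f(x_0)-f(x_\tau)\|^2\ge c_1.
\]

Let $\bar f_o$ and $\sigma_o^2$ be the mean and the variance of $f$ under $\nu_o$. A trial has value
\[
Y=\cE_{\nu_o\nu_{o'}^\top}(f)=\sigma_o^2+\|\bar f_o-\bar f_{o'}\|^2+\sigma_{o'}^2\in[0,64].
\]
Write $f(x_0)-f(x_\tau)$ as the sum of $f(x_0)-\bar f_o$, $\bar f_o-\bar f_{o'}$ and $\bar f_{o'}-f(x_\tau)$. Since $\E\|f(x_0)-\bar f_o\|^2=\E\sigma_o^2$, and likewise for $o'$, we get $\E Y\ge c_1/3$.

A trial is dropped with probability at most $2c_1/1000$. So, counting dropped trials as zero, the expected value of a trial is at least $c_1/3-128c_1/1000>c_1/5$. For large $C_2$, the average value is at least $c_1/10$ with probability at least $0.9$, by Chebyshev's inequality.

A hub $o$ that is not light violates the test in step 3 with probability at most $2e^{-Z\lambda(o)/3}$, by the Chernoff bound. For large $C_2$, a union bound shows that the test passes with probability at least $0.9$. This proves item 1 with $c_0=c_1/10$.

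\paragraph{Crossing}
Condition on step 1, and suppose it returns no cut. For one trial, draw $x\sim\nu_o$ and $x'\sim\nu_{o'}$. Dropping trials, or returning zero, only decreases $\cE_D(\ones_S)$. So the conditional expectation of $\cE_D(\ones_S)$ is at most the probability that $S$ separates $x$ from $x'$.

If it does, then $\hat S$ separates two consecutive nodes of the sequence
\[
x,\ o,\ x_0,\ x_\tau,\ o',\ x'.
\]
Four of the five consecutive pairs have law $C$, up to order. By Lemma~\ref{lem.probe}(2), each of them is separated with probability $O(\Delta(S))$. The pair $(x_0,x_\tau)$ is separated only if the walk crosses $\partial S$. By Theorem~\ref{thm.walk}(1), this has probability at most $T\sum_{e\in\partial S}\E_g|J_g(e)|$.

The pairs $(g^{(j)},J^{(j)})$ form a sample in the sense of Section~\ref{sec.family}, where $J^{(j)}=0$ for a run that returns a cut. Averaging over step 1 gives $\E\,\cE_D(\ones_S)\le(O(1)+\kappa T)\Delta(S)$. This is item 2.

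\paragraph{Running Time}
Step 1 takes time $\tO(pN)$ apart from the oracle calls. Validity gives $T(1+\sqrt\Lambda)=O(\sqrt{dN})$. By Theorem~\ref{thm.walk}(2) and Lemma~\ref{lem.family}(3), the expected number of steps in all trials, given step 1, is
\[
\tO\Big(\sqrt N\,|Q|\Big(1+\frac1N\sum_j\|J^{(j)}\|_1\Big)\Big).
\]
The set $Q$ is no larger than the hub set of any run $j$. So Lemma~\ref{lem.probe} bounds the expectation of this quantity by $\tO(p\sqrt N)$. Each step takes time $O(Nd)$, for a total of $\tO(pN^{3/2})$.

To apply $D$ to a vector, compute its average under each $\nu_o$, sum these averages over the trials, and distribute the results through $C$. This takes time $O(p+Z)=\tO(p)$, and $D^\top$ is handled in the same way. This proves item 3. \qed

\section{Completing the Analysis}\label{sec.final}

\subsection{From Responses to a Sparse Cut}

\begin{theorem}\label{thm.reduction}
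For valid parameters $(k,\theta,N)$, there is a randomized algorithm that makes $\tO(N)$ oracle calls and uses $\tO(pN^{3/2})$ additional time. For any fixed $\kappa$-controlled set $S$ with $\mu(S),\mu(\bar S)>0$, with high probability it returns a cut of ratio $O(\kappa\sqrt d/\theta)\cdot\Psi_G(S)$.
\end{theorem}

\begin{proof}
Put $\rho=\kappa\sqrt d/\theta$. We first describe one run at a threshold $\alpha$.

\emph{The run.} Let $\Pi=\diag(\pi)$, and let $\mathcal H\subseteq\R^X$ be the orthogonal complement of $\sqrt\pi$. For a response $D$, let $L_D$ be the symmetric matrix of the quadratic form $\cE_D$, and let
\[
A_D=\tfrac18\,\Pi^{-1/2}L_D\Pi^{-1/2}.
\]
The bounds on row and column sums give $\cE_D(z)\le8\E_\pi z^2$, so $0\preceq A_D\preceq I$. Also $A_D\sqrt\pi=0$, so $A_D$ maps $\mathcal H$ to itself.

A run has $R=\lceil768\ln n/c_0\rceil$ rounds. In round $t$, let $Y_t=\sum_{s<t}A_{D_s}$ and $\ell=R^2$. Let $P_t$ equal $(I-Y_t/(2\ell))^\ell$ on $\mathcal H$, and zero on $\sqrt\pi$. Draw a Gaussian matrix $\Xi\in\R^{X\times d}$, and let $v$ be given by the rows of $\Pi^{-1/2}P_t\Xi$, scaled so that $\E_\pi\|v\|^2=1$. Note that $\E_\pi v=0$. Call $\Respond(v)$. If it returns a cut, stop; otherwise let $D_t$ be the response. Computing $v$ takes time $\tO(p)$.

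\emph{The potential.} Let $\Phi_t=\tr e^{-Y_t}$, where all traces are taken on $\mathcal H$. Then $\Phi_1\le n$. For $0\le y\le R$ we have $\frac12e^{-y}\le(1-y/(2\ell))^{2\ell}\le e^{-y}$. Hence $\frac12e^{-Y_t}\preceq P_t^2\preceq e^{-Y_t}$ on $\mathcal H$.

Let $\tilde v$ be given by the rows of $\Pi^{-1/2}P_t$. Then $\E_\pi\tilde v=0$, $\E_\pi\|\tilde v\|^2=\tr P_t^2$, and $\cE_D(\tilde v)=8\tr(A_DP_t^2)$. The variance of an embedding is a non-negative combination of its squared distances, and so is $\cE_D$. By Fact~\ref{fact.tools}(4), with probability at least $0.9$ every response $D$ satisfies
\[
\cE_D(v)\le3\cdot\frac{\cE_D(\tilde v)}{\E_\pi\|\tilde v\|^2}\le\frac{48\tr(A_De^{-Y_t})}{\Phi_t}.
\]
The Golden--Thompson inequality and $e^{-A_D}\preceq I-A_D/2$ give
\[
\Phi_{t+1}\le\Phi_t-\tfrac12\tr(A_{D_t}e^{-Y_t}).
\]
So the potential never increases. By Theorem~\ref{thm.respond}(1), given any history, round $t$ returns a cut or achieves $\Phi_{t+1}\le(1-c_0/96)\Phi_t$ with probability at least $\frac12$. By Azuma's inequality, with probability at least $0.9$ the run either returns a cut or has at least $R/4$ rounds with such a decrease.

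In the second case, $\Phi_{R+1}\le ne^{-c_0R/384}$. So all eigenvalues of $Y_{R+1}$ on $\mathcal H$ are at least $c_0R/768$. Testing on the vector $\Pi^{1/2}(\ones_S-\pi(S)\ones)\in\mathcal H$ gives
\begin{equation}\label{eq.lower}
\sum_{t=1}^R\cE_{D_t}(\ones_S)\ \ge\ \frac{c_0R}{96}\,\pi(S)\pi(\bar S)\ \ge\ \frac{c_0R}{192}\min\{\pi(S),\pi(\bar S)\}.
\end{equation}

\emph{The run finds a cut.} Set $D_t=0$ once a cut has been found. By Theorem~\ref{thm.respond}(2), the left side of~\eqref{eq.lower} has expectation at most
\[
O(R\rho)\,\Delta(S)=O(R\rho)\cdot\frac{\Psi_G(S)}\alpha\cdot\min\{\pi(S),\pi(\bar S)\}.
\]
Let $\alpha^*=C_3\,\rho\,\Psi_G(S)$ for a large constant $C_3$. If $\alpha\ge\alpha^*$, then Markov's inequality shows that~\eqref{eq.lower} holds with probability at most $0.1$. So the run returns a cut of ratio less than $2\alpha$ with probability at least $0.8$. We abort any run that exceeds ten times the bound on its expected time, which leaves a success probability of at least $0.7$.

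\emph{Choosing the threshold.} Perform $O(\log n)$ runs for each power of two $\alpha$ between $p^{-C_0}/4$ and $2p^{C_0}$. Return a cut found at the smallest threshold, or a single terminal if no cut is found. If $0<\alpha^*\le p^{C_0}$, some threshold lies in $[\alpha^*,2\alpha^*]$, so with high probability the output has ratio less than $4\alpha^*$. If $\alpha^*=0$, the smallest threshold yields a cut of ratio less than $p^{-C_0}$, and hence of ratio zero. If $\alpha^*>p^{C_0}$, every cut satisfies the claim.
\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorems~\ref{thm.main}, \ref{thm.power} and~\ref{thm.general}]
Apply Theorem~\ref{thm.reduction} with items 1, 2 and 3 of Lemma~\ref{lem.params}, respectively. In each case $\kappa$ is a constant, and $\sqrt d/\theta$ is the claimed ratio up to a constant factor. For Theorem~\ref{thm.general}, note that $\theta^{-2}=O(1/\epsilon)=O(\log n)$.
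\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.main}]
For items 1 and 3, take $k=1$ in Theorem~\ref{thm.main}. For item 2, take $k=\max\{1,\lceil\log_2\beta\rceil\}$. Then $k=o(d)$, so $\sum_{j\le k}\binom dj\le(ed/k)^k=n^{o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.graph}]
A disconnected graph either has a cut of ratio zero or has all its terminals in one component. So we may assume that the graph is connected. Every cut has imbalance one and $p=O(n+m)$. By Corollary~\ref{cor.main}(1), it suffices to implement the flow oracle in time $\tO(m)$.

The algorithm of Peng~\cite{Peng}, which builds on Sherman~\cite{She13}, takes an undirected graph and a demand $b$ and runs in time $\tO(m)$. With high probability it returns a flow that routes $b$ exactly, together with a set $S$ such that the congestion of the flow is at most $2b(S)/\delta_G(S)$. This guarantee can be checked, so we repeat the algorithm until it holds. Apply it to the demand $\alpha b$. If the congestion is at most one, the flow is a hypergraph flow with demand $\alpha b$. Otherwise $\delta_G(S)<2\alpha\,b(S)$.
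\end{proof}

\appendix
\section{Omitted Proofs}\label{sec.omitted}

\begin{proof}[Proof of Lemma~\ref{lem.examples}]
For a standard hyperedge or an arc, we have $|T_h|=\min\{|h\cap S|,|h\setminus S|\}$, and $u_h(i)=1$ whenever $|h|\ge2$. In a graph, the numerator of $\imb(S)$ is therefore the total weight of the edges or arcs with exactly one endpoint in $S$. This gives items 1 and 3. If $\mu$ is the weighted degree, then
\[
\sum_hw_h\min\{|h\cap S|,|h\setminus S|\}\le\min\{\mu(S),\mu(\bar S)\},
\]
which gives item 4.

For item 2, write $F_h=F_h^\pm$. Each $i\in T_h$ satisfies $u_h(i)\le F_h(\{i\})\le F_h(T_h)=\delta_h(S)$, and $|T_h|\le r$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.moments}]
Let $y$ be a random hypergraph flow that witnesses the admissibility of $J$.

For item 1, the case $\delta_G(S)=0$ follows from Lemma~\ref{lem.cross}, so assume $\delta_G(S)>0$. The base polytope inequalities for $\{i\}$ and $h\setminus\{i\}$ give $|y_h(i)|\le w_hu_h(i)$. So on the incidence edge $e=\{i,h\}$ we have $|J(e)|\le\bar u_e$, where $\bar u_e=w_hu_h(i)/(\alpha\mu(V))$. It follows that $\|J(e)\|_q\le\|J(e)\|_1^{1/q}\,\bar u_e^{1-1/q}$. By the definition of imbalance, $\sum_{e\in\partial S}\bar u_e\le\beta\Delta(S)$. H\"older's inequality and Lemma~\ref{lem.cross} give
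\[
\sum_{e\in\partial S}\|J(e)\|_q\le\big(3\Delta(S)\big)^{1/q}\big(\beta\Delta(S)\big)^{1-1/q}\le3\beta^{1-1/q}\Delta(S).
\]

For item 2, let $q=1+a$, fix a hyperedge $h$, and let $t=|T_h|$. By~\eqref{eq.capacity}, the $j$ largest values of $|y_h(i)|$ sum to at most $2w_hj^a$. So the $j$-th largest is at most $2w_hj^{a-1}$, and
\[
\sum_{i\in T_h}|y_h(i)|^q\le(2w_h)^q\sum_{j=1}^tj^{a^2-1}\le(2w_h)^q\,\frac{t^{a^2}}{a^2}.
\]
H\"older's inequality, together with $(q-1+a^2)/q=a$, gives
\[
\sum_{i\in T_h}\|y_h(i)\|_q\le t^{1-1/q}\Big(\E\sum_{i\in T_h}|y_h(i)|^q\Big)^{1/q}\le2a^{-2}w_ht^a=2a^{-2}w_h\delta_h(S).
\]
Sum over $h$ and divide by $\alpha\mu(V)$.
\end{proof}

\end{document}
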